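\documentclass[10pt,a4paper]{amsart}
\usepackage{a4,amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\bn}{\mathbf n}
\newcommand{\e}{\varepsilon}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

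\title[The spectrum of multi-matrix quantum mechanics]{The large $N$ spectrum of gauged multi-matrix quantum mechanics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the large $N$ limit of the excitation spectrum of $d\ge2$ interacting Hermitian $N\times N$ matrices in the $U(N)$-invariant sector. The result covers all \emph{uniformly convex} polynomial potentials, whatever the size of the coupling, and the massive Yang--Mills potential at small coupling. Every excitation energy converges, and the limits are exactly the energies of a free Bose gas whose modes are created by single traces. We deduce that the limiting spectrum has Hagedorn growth and that these models undergo a deconfinement transition.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper is about the low-lying spectrum, for large $N$, of the Schr\"odinger operator
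\begin{equation}\label{eq:H}
H=-\frac1{2N^2}\Delta+N^2\tr V(x_1,\dots,x_d),\qquad d\ge2 .
\end{equation}
The $x_i$ are Hermitian $N\times N$ matrices, $\tr=N^{-1}\Tr$, and $\Delta$ is the Laplacian of the norm $|x|^2=\sum_i\tr x_i^2$. The potential $V$ is a self-adjoint noncommutative polynomial which does not depend on $N$. This is \emph{matrix quantum mechanics} in the scaling of 't~Hooft \cite{tH}. The gauged theory retains only the \emph{singlets}, that is, the wave functions invariant under simultaneous conjugation by $U(N)$. Let $E_0<E_1\le E_2\le\cdots$ be the singlet eigenvalues, repeated according to multiplicity. They are of order $N^2$, and we are interested in the differences $E_k-E_0$, which are of order one.

The example $V=\frac12\sum_ix_i^2$ shows what to expect. The singlets are spanned by products of traces of words in the creation operators, and a word of length $n$ carries the energy $n$. These products satisfy no relation up to level $N$. Hence the limiting spectrum is that of a free Bose gas with one mode for each cyclic word, and the number of levels below $E$ grows like $d^E$. This exponential law is called \emph{Hagedorn growth}. Moreover, the logarithm of the partition function
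\begin{equation}\label{eq:Z}
Z_N(\beta):=\sum_{k\ge0}e^{-\beta(E_k-E_0)}
\end{equation}
is bounded for $\beta>\log d$ and is of order $N^2$ for $\beta<\log d$. This change is the \emph{deconfinement transition} \cite{Sun,AMMPV}.

It has been expected for more than forty years that interactions preserve this picture. According to the collective field theory of Jevicki and Sakita \cite{JS} and the classical limit of Yaffe \cite{Yaf}, the excitation energies should converge to those of non-interacting bosons, created by the single traces $\Tr P(x)$. The numerical computations of spectra and covariances in \cite{dMK,MMR,Fre} rest on this expectation. The Hagedorn and deconfinement phenomena were analyzed in perturbation theory in \cite{AMMPV}. For one matrix, the singlets are free fermions \cite{BIPZ} and the spectrum can be computed \cite{MO}. No such reduction exists for $d\ge2$. As far as we know, the convergence of the excitation spectrum has not been proved for any non-quadratic potential in that case.

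The rigorous theory of several matrices mostly concerns the Gibbs measures $e^{-N^2\tr V}dx$. We refer to \cite{GMS} for a central limit theorem at small coupling, to \cite{GS,Jek1,Jek2,JNP} for convex potentials, and to \cite{Diez} for the spectrum of the free Laplacian under convexity assumptions. The works closest to ours are those of Dabrowski \cite{Dab} and of Gangbo, Jekel, Nam and Palmer \cite{GJNP}, on the large $N$ limit of convex matrix control problems. They determine the leading order of a value function, which for \eqref{eq:H} corresponds to energies of size $N^2$. Resolving the eigenvalues at order one raises two further difficulties. The ground state is not explicit, and its square is not given as a single-trace Gibbs measure. More seriously, a central limit theorem for traces only produces \emph{some} eigenvalues, and one has to prove that there are no others. For mean field Bose gases the analogous statement is the validity of Bogoliubov theory \cite{Sei,LNSS}. There the $N$-particle space embeds exactly into the limiting Fock space, and we have no such embedding here.

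\subsection*{Summary of the main results}
We treat two classes of potentials. In the first, $\tr V$ is uniformly convex and the couplings are arbitrary. The second consists of the massive Yang--Mills potentials
\begin{equation}\label{eq:YM}
V=\frac12\sum_ix_i^2-g\sum_{i<j}[x_i,x_j]^2,
\end{equation}
where $g\ge0$ is small and independent of $N$. For $g>0$ these are not convex.

Let $\psi_0$ be the normalized ground state. We show that for each self-adjoint polynomial $P$ the limits
\begin{equation}\label{eq:tau}
\tau(P):=\lim_{N\to\infty}\int\tr P\,\psi_0^2\,dx,\qquad
\sigma(P):=\lim_{N\to\infty}\Var_{\psi_0^2}(\Tr P)
\end{equation}
exist. With $\cD P$ denoting the cyclic gradient, define the \emph{single-trace frequencies}
\begin{equation}\label{eq:omega}
\omega_j:=\inf_{\dim F=j}\ \max_{P\in F\setminus\{0\}}\ \frac{\tau\big(\sum_i(\cD_iP)^2\big)}{2\sigma(P)},\qquad j\ge1 .
\end{equation}
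Here $F$ runs over the real spaces of self-adjoint polynomials on which $\sigma$ is positive definite. Let $0=\cE_0<\cE_1\le\cdots$ be the list, with multiplicities, of all finite sums $\sum_jn_j\omega_j$ with integers $n_j\ge0$. Our main result, Theorem \ref{thm:main}, states that
\[
\lim_{N\to\infty}(E_k-E_0)=\cE_k\qquad\text{for every }k.
\]
It also states that the real-time vacuum correlations of single traces converge to those of the free field with these frequencies.

In Theorem \ref{thm:thermal} we deduce that the $\cE_k$ have Hagedorn growth, that $Z_N$ converges to the partition function of the Bose gas at low temperature, and that $\log Z_N$ is of order $N^2$ at high temperature. For \eqref{eq:YM}, the transition takes place within $O(g)$ of $\beta=\log d$.

The proof starts from the fact that $-N^{-2}\log\psi_0$ is the value function of an ergodic control problem. After a truncation of the potential, convexity places its Hessian between two constants which do not depend on $N$. The optimality system and its linearization then become contractions, and so their solutions can be approximated by polynomials in the noise. We borrow the approximation by trace polynomials from Jekel \cite{Jek1,Jek2}, and the use of forward--backward equations for matrices from \cite{Dab}. Dimension-free Hessian bounds were combined with a linearized optimality system, in mean field control, by Gangbo and M\'esz\'aros \cite{GM}. In our setting these tools give a limit $\Omega$ for the Helffer--Sj\"ostrand operator \cite{HS} of the ground state, and the $\omega_j$ are eigenvalues of $\Omega$. To exclude additional eigenvalues of $H$, we show that differentiating the lowest additional eigenfunction would produce a lower one.

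Section \ref{sec:prelim} lists the assumptions and the basic estimates on the ground state. Section \ref{sec:process} contains the polynomial approximation of the ground state process. In Section \ref{sec:fields} we construct $\Omega$ and prove a compactness lemma for equivariant maps. The convergence of the spectrum is proved in Section \ref{sec:spectrum}, and its thermodynamic consequences in Section \ref{sec:further}. The truncation is carried out in Appendix \ref{app:trunc}.

\section{Preliminaries}\label{sec:prelim}

Let $\M$ be the space of $d$-tuples of Hermitian $N\times N$ matrices. We set $x\cdot y:=\sum_i\tr(x_iy_i)$ and $|x|^2:=x\cdot x$, and we denote by $|x|_\infty$ the largest operator norm of the $x_i$. Gradients and Hessians refer to this inner product, and
\[
Df:=N^{-1}\nabla f .
\]
A \emph{field} is a $U(N)$-equivariant map $\M\to\M$. A \emph{polynomial field} is a $d$-tuple of self-adjoint noncommutative polynomials which do not depend on $N$. An example is the cyclic gradient $\cD P=\nabla\tr P=D\Tr P$ of a self-adjoint polynomial $P$. A \emph{trace polynomial} is a polynomial, independent of $N$, in the matrices and in the normalized traces of their words. The GUE measure $\gamma$ on $\M$ has density proportional to $e^{-N^2|x|^2/2}$.

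Almost every object below is a sequence indexed by $N$, and we suppress this index. Unspecified limits are taken as $N\to\infty$. Constants do not depend on $N$, and estimates are asserted for large $N$. We write $\|\cdot\|_q$ for $L^q$ norms, and
\[
\nn Y:=\limsup_{N\to\infty}\|Y\|_2 .
\]

\subsection{Assumptions}
Our main results hold under either of the following assumptions.
\begin{equation}\label{H1}
\text{There is $m>0$ such that $\nabla^2\tr V\ge m^2$ on $\M$, for all $N$.}\tag{H1}
\end{equation}
\begin{equation}\label{H2}
\text{$V$ is given by \eqref{eq:YM}, with $0\le g\le g_0$.}\tag{H2}
\end{equation}
Here $g_0>0$ is a small constant which depends only on $d$. Any positive mass in \eqref{eq:YM} can be reduced to one by scaling. An example for \eqref{H1} is
\[
V=\frac{m^2}2(x_1^2+x_2^2)+a(x_1^2+x_2^2)^2-b[x_1,x_2]^2,\qquad 0\le b\le a<\infty .
\]
Indeed, for $b=0$ and $b=a$ the trace of the quartic part is a multiple of the fourth power of a Schatten $4$-norm, namely that of $\binom{x_1}{x_2}$ and that of $x_1+ix_2$.

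Most of the work will be done for a class of potentials with bounded Hessian.

\begin{definition}\label{def:tame}
A smooth field $K$ is \emph{tame} if the following hold.
\begin{itemize}
\item[(1)] $|K'(x)h|\le C|h|$ and $|(K'(x)-K'(y))h|\le C|x-y|\,|h|_\infty$ for all $x,y,h\in\M$.
\item[(2)] For all $r,\e>0$ there is a polynomial field $v$ such that $|K(x)-v(x)|\le\e$ and $|K'(x)h-v'(x)h|\le\e|h|$ whenever $|x|_\infty\le r$.
\end{itemize}
An invariant function $W:\M\to\R$ is a \emph{regular potential}, with constants $0<m\le M$, if $\nabla W$ is tame and $m^2\le\nabla^2W\le M^2$.
\end{definition}

\begin{lemma}\label{lem:cutoff}
Let $\chi\in C_c^\infty(\R)$ be real and write $\chi(x):=(\chi(x_i))_i$. If $v$ is a polynomial field and $P$ is a self-adjoint polynomial, then $v\circ\chi$ and $\nabla(\tr P\circ\chi)$ are tame.
\end{lemma}

\begin{proof}
We use Fourier inversion and Duhamel's formula
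\[
\frac d{dt}\Big|_{t=0}e^{is(a+th)}=is\int_0^1e^{i\alpha sa}\,h\,e^{i(1-\alpha)sa}\,d\alpha .
\]
They show that each component of either field is a finite sum of integrals of words $e^{is_1x_{i_1}}\cdots e^{is_kx_{i_k}}$ against complex measures whose absolute moments are all finite. Property (1) follows from Duhamel's formula and from $|e^{isa}-e^{isb}|\le|s|\,|a-b|$. For (2), restrict the measures to a large compact set and replace the exponentials by Taylor polynomials.
\end{proof}

\subsection{The ground state}
Let $W$ be smooth and invariant, with $\nabla^2W\ge m^2$. The operator $H=-\frac1{2N^2}\Delta+N^2W$ has compact resolvent, and its normalized ground state $\psi_0=e^{-N^2u}$ is positive and invariant. Set
\[
\mu:=\psi_0^2\,dx,\qquad p:=\nabla u,\qquad A:=\nabla^2u,\qquad
L:=\psi_0^{-1}(H-E_0)\psi_0=-\frac{\Delta}{2N^2}+p\cdot\nabla .
\]
Then $\int fLf\,d\mu=\frac12\int|Df|^2d\mu$, and the eigenvalues of $L$ on invariant functions are $\lambda_k:=E_k-E_0$. The function $u$ solves the Hamilton--Jacobi equation $-\frac1{2N^2}\Delta u+\frac12|\nabla u|^2=W-N^{-2}E_0$. Differentiating it, we obtain
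\begin{equation}\label{eq:Lp}
Lp=\nabla W,
\end{equation}
where $L$ acts on each component. The next lemma goes back to Brascamp and Lieb \cite{BL}.

\begin{lemma}\label{lem:hessian}
We have $A\ge m$. If $\nabla^2W\le M^2$, then $A\le M$.
\end{lemma}

\begin{proof}
Consider a function $e^{-N^2\varphi}$ with $a\le\nabla^2\varphi\le b$. Multiplication by $e^{-\e N^2W}$ changes these bounds to $a+\e m^2$ and $b+\e M^2$. The operator $e^{\e\Delta/2N^2}$ changes them to $a/(1+\e a)$ and $b/(1+\e b)$. This is \cite[Theorem 4.3]{BL} for the lower bound and H\"older's inequality for the upper bound. By Trotter's formula, $e^{-tH}$ transports the bounds along $\dot a=m^2-a^2$ and $\dot b=M^2-b^2$. Start from $\varphi=m|x|^2/2$ and let $t\to\infty$.
\end{proof}

The Bakry--\'Emery theory \cite{BGL} now gives
\begin{equation}\label{eq:BE}
\Var_\mu f\le\frac1{2m}\|Df\|_2^2,\qquad\qquad
\mu\Big(f\ge\int f\,d\mu+s\Big)\le e^{-ms^2}\quad\text{if }|Df|\le1 .
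\end{equation}
It also gives the hypercontractivity of $e^{-tL}$ and the bound $|De^{-tL}f|\le e^{-tL}|Df|$. Writing $f=e^{-tL}e^{tL}f$ with $t$ large, we infer that for $2\le q<\infty$,
\begin{equation}\label{eq:Lq}
\|f\|_q+\|Df\|_q\le C(q,\Lambda,m)\|f\|_2\qquad\text{if }f=\mathbf 1_{[0,\Lambda]}(L)f .
\end{equation}

\begin{lemma}\label{lem:tail}
Let $R_0^2:=\int|x|^2d\mu$. Then $R_0$ is bounded in terms of $d$, $m$, $|\nabla W(0)|$ and $\int(W-W(0))\,d\gamma$, and
\[
\mu\big(|x|_\infty\ge R_0+s\big)\le2d\,e^{-mNs^2/8}\qquad\text{for }s\ge\sqrt{40/m}.
\]
\end{lemma}

\begin{proof}
Using the square root of the density of $\gamma$ as a trial function, we find $\int W\,d\mu\le N^{-2}E_0\le d/8+\int W\,d\gamma$. The bound on $R_0$ follows from uniform convexity. By invariance, $\int x_i\,d\mu=c_iI$ with $|c_i|\le R_0$. For a unit vector $e\in\mathbb C^N$, the function $f=e^*x_ie$ satisfies $|Df|^2=1/N$. Apply \eqref{eq:BE} to $\pm f$, for $e$ in a $1/4$-net of the sphere with at most $81^N$ points.
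\end{proof}

\subsection{Comparison with the oscillator}
Let $\ell_0(N)\le\ell_1(N)\le\cdots$ be the numbers $\lambda_k$ for $W=|x|^2/2$. The multiplicity $a_n(N)$ of the level $n$ is the dimension of the space of invariant polynomials of degree $n$. We recall the theorems of Procesi and Razmyslov \cite{Pro}. Invariant polynomials are generated by traces of words, with no relation in degree $n\le N$. Equivariant polynomial maps are combinations of words with invariant polynomial coefficients. Counting multisets of cyclic words, we get
\begin{equation}\label{eq:an}
a_n(N)\le a_n,\quad\text{with equality for }n\le N,\qquad\text{where}\quad\sum_na_nz^n=\prod_{k\ge1}\frac1{1-dz^k}.
\end{equation}
In particular $d^n\le a_n\le Cd^n$. Let $\ell_k$ be the list of the integers $n\geq 0$, each repeated $a_n$ times. Then $\ell_k(N)\ge\ell_k$, with equality for large $N$. The following is Milman's contraction principle \cite{Mil}, restricted to singlets.

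\begin{lemma}\label{lem:milman}
We have $\lambda_k\ge m\,\ell_k(N)$. If $\nabla^2W\le M^2$, then $\lambda_k\le M\ell_k(N)$.
\end{lemma}

\begin{proof}
By Caffarelli's theorem \cite{Caf,Kol}, the Brenier map $T$ from $e^{-\varphi_1}dx$ to $e^{-\varphi_2}dx$ is $1$-Lipschitz if $\nabla^2\varphi_1\le a\le\nabla^2\varphi_2$ for some constant $a>0$. When both measures are invariant, $T$ is equivariant by uniqueness. Then $f\mapsto f\circ T$ is an isometry which preserves invariance and does not increase the Dirichlet form. By Lemma \ref{lem:hessian}, this applies to the map from the Gaussian measure proportional to $e^{-mN^2|x|^2}dx$ to $\mu$. It also applies to the map from $\mu$ to the one proportional to $e^{-MN^2|x|^2}dx$. The min--max principle concludes the proof.
\end{proof}

\section{Polynomial approximation of the ground state process}\label{sec:process}

In this section and the next one, $W$ is a regular potential with constants $m,M$.

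\subsection{Admissible families}

\begin{definition}
A family $\Gamma$ of random elements of $\M$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(a)] For each $Y\in\Gamma$ there is $c>0$ such that $\mathbb P(|Y|_\infty>r)\le e^{-cNr^2}$ for all large $r$ and $N$.
\item[(b)] The normalized trace of each word in the components of members of $\Gamma$ converges in probability to a constant.
\end{itemize}
We denote by $\cA(\Gamma)$ the closure, for the seminorm $\nn\cdot$, of the $d$-tuples of self-adjoint polynomials in the components of members of $\Gamma$.
\end{definition}

By (a), the convergence in (b) holds in every $L^q$, $q<\infty$. Hence self-adjoint trace polynomials also belong to $\cA(\Gamma)$.

\begin{lemma}\label{lem:closure}
Let $\Gamma$ be admissible.
\begin{itemize}
\item[(i)] If $Y,Z\in\cA(\Gamma)$, then $Y\cdot Z$ converges in $L^1$ to a constant.
\item[(ii)] If $\Gamma'\subset\cA(\Gamma)$ satisfies {\rm(a)}, then $\Gamma'$ is admissible and $\cA(\Gamma')\subset\cA(\Gamma)$.
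\item[(iii)] Let $K$ be tame and $h\in\cA(\Gamma)$. If $\nn{Z_n-Z}\to0$ as $n\to\infty$, then $\nn{(K'(Z_n)-K'(Z))h}\to0$. If $Z\in\cA(\Gamma)$, then $K(Z),K'(Z)h\in\cA(\Gamma)$.
\item[(iv)] Let $\cS$ be a space of sequences which is closed and separable for $\nn\cdot$. If $Z_t\in\cS$ is jointly measurable and $\sup_{t,N}\|Z_t\|_2<\infty$, then $\int Z_t\,\nu(dt)\in\cS$ for every finite measure $\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) reduces to polynomials by the Cauchy--Schwarz inequality. For (ii), write $Y_1Y_2-Q_1Q_2=Y_1(Y_2-Q_2)+(Y_1-Q_1)Q_2$. Choose first the polynomial $Q_2$ and then $Q_1$, and iterate. For (iii), since $K'$ is bounded, we may assume that $h$ is a polynomial. Then $|h|_\infty$ is bounded outside an exponentially small event, and the first claim follows from Definition \ref{def:tame}(1). For the second claim we may therefore assume that $Z$ is a polynomial too, and Definition \ref{def:tame}(2) applies. For (iv), let $(S_n)$ be dense in $\cS$ and let $n(t)$ be the first index such that $\nn{Z_t-S_{n(t)}}<\e$. This measurable function takes finitely many values outside a set of $\nu$-measure $\e$. Minkowski's inequality and Fatou's lemma finish the proof.
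\end{proof}

Let $B$ be the Brownian motion on $\M$ with generator $\Delta/2N^2$. Let $X_0$ be admissible and independent of $B$. We set $\cF_t:=\sigma(X_0,B_{[0,t]})$ and $\E_t:=\E[\,\cdot\,|\cF_t]$. Suppose $Q$ is a trace polynomial in $X_0$ and finitely many $B_s$. Wick's formula gives a finite expansion
\begin{equation}\label{eq:wick}
\E_tQ=Q_0+N^{-2}Q_1+N^{-4}Q_2+\cdots,
\end{equation}
where the $Q_l$ are trace polynomials in $X_0$ and $B_{[0,t]}$ (see \cite[Section 3]{Jek1}).

\begin{lemma}\label{lem:wick}
The family $\{X_0\}\cup\{B_t\}_{t\ge0}$ is admissible, and $\E_t$ maps $\cA(X_0,B)$ into $\cA(X_0,B_{[0,t]})$. If $Z\in\cA(X_0,B)$ and $z$ is $\cF_0$-measurable with $\nn z<\infty$, then $z\cdot(Z-\E_0Z)\to0$ in $L^1$.
\end{lemma}

\begin{proof}
If $Z$ is a polynomial, the Gaussian Poincar\'e inequality gives
\[
\Var(z\cdot Z\,|\,\cF_0)\le CN^{-2}|z|^2(1+|X_0|_\infty)^{C}.
\]
Together with \eqref{eq:wick}, this proves all the claims for polynomials. The general case follows by density.
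\end{proof}

\subsection{The optimality system and its linearization}
The \emph{ground state process} and its derivative with respect to the initial point solve
\begin{equation}\label{eq:sde}
dX_t=-p(X_t)\,dt+dB_t,\qquad \dot J_t=-A(X_t)J_t,\quad J_0=I .
\end{equation}
The process has generator $-L$ and is reversible with respect to $\mu$. By Lemma \ref{lem:hessian}, $\|J_t\|\le e^{-mt}$, and two solutions with the same noise approach each other at the rate $e^{-mt}$. Comparing with a stationary solution, we see that $\|X_t\|_2$ is bounded uniformly in $t$ and $N$.

Fix an $\cF_0$-measurable $w\in\cA(X_0)$ with $|w|\le C$. For a trace polynomial $Q$ in $X_0$ and $B$, let $\delta Q$ be its derivative with respect to $X_0$ in the direction $w$. Let $\cS_w$ be the closure for $\nn\cdot$ of the set of pairs $(Q,\delta Q)$, where $Q$ runs over the $d$-tuples of self-adjoint trace polynomials. This is a separable subspace of $\cA(X_0,B)^2$.

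\begin{proposition}\label{prop:picard}
If $(Z,Z')\in\cS_w$ and $K$ is tame, then $(K(Z),K'(Z)Z')\in\cS_w$. Moreover,
\[
(X_t,J_tw)\in\cS_w\quad\text{for all }t\ge0,\qquad\text{and}\qquad\big(p(X_0),A(X_0)w\big)\in\cS_w .
\]
\end{proposition}

\begin{proof}
{\bf Step 1.} {\it Stability of $\cS_w$.} Let $(Q_n,\delta Q_n)$ converge to $(Z,Z')$. By Lemma \ref{lem:closure}(iii), the pairs $(K(Q_n),K'(Q_n)\delta Q_n)$ converge to $(K(Z),K'(Z)Z')$. For fixed $n$, the norm $|Q_n|_\infty$ is bounded outside an exponentially small event. Hence, by Definition \ref{def:tame}(2), the $n$-th pair is a limit of pairs $(v(Q_n),\delta(v(Q_n)))$ with $v$ polynomial. This proves the first claim. The space $\cS_w$ is also stable under $\E_t$, by \eqref{eq:wick} and because $\delta$ commutes with $\E_t$. It is stable under integration by Lemma \ref{lem:closure}(iv).

{\bf Step 2.} {\it A fixed point equation.} From now on, $K(x):=M^2x-\nabla W(x)$. This field is tame and $\|K'\|\le M^2-m^2$. For an adapted process $\varphi$, set
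\[
(\cR\varphi)_t:=\int_t^\infty e^{-M(s-t)}\,\E_t\varphi_s\,ds,\qquad
(\cG\varphi)_t:=\int_0^te^{-M(t-s)}(\cR\varphi)_s\,ds .
\]
For the norm $\sup_t\|\cdot\|_2$, the operator $\cG$ has norm at most $M^{-2}$. By \eqref{eq:Lp}, the field $r(x):=Mx-p(x)$ solves $(L+M)r=K$. It is Lipschitz, so It\^o's formula gives $r(x)=\int_0^\infty e^{-Ms}\E[K(X_s)|X_0=x]\,ds$. We differentiate this identity in $x$ and use the Markov property. With $Y_t:=J_tw$, we obtain
\begin{equation}\label{eq:backward}
MX-p(X)=\cR\big(K(X)\big),\qquad MY-A(X)Y=\cR\big(K'(X)Y\big).
\end{equation}
Inserting this in \eqref{eq:sde} yields
\begin{equation}\label{eq:fixed}
X=X^{0}+\cG\big(K(X)\big),\qquad Y=Y^{0}+\cG\big(K'(X)Y\big),
\end{equation}
where $X^0_t:=e^{-Mt}X_0+B_t-M\int_0^te^{-M(t-s)}B_s\,ds$ and $Y^0_t:=e^{-Mt}w$. Each equation is a contraction in its unknown, with the ratio $\vartheta:=1-m^2/M^2<1$.

{\bf Step 3.} {\it Iteration.} Define
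\[
X^{n+1}:=X^0+\cG\big(K(X^n)\big),\qquad Y^{n+1}:=Y^0+\cG\big(K'(X^n)Y^n\big).
\]
By Step 1, $(X^n_t,Y^n_t)\in\cS_w$. These processes are bounded in $L^2$ uniformly in $n,t,N$, and $\|X^n_t-X_t\|_2\le C\vartheta^n$. Hence $X_t\in\cA(X_0,B)$. Iterating the second equation of \eqref{eq:fixed} with $X$ fixed, and using Lemma \ref{lem:closure}(iii), we also get $Y_t\in\cA(X_0,B)$.

Now write
\[
K'(X^n)Y^n-K'(X)Y=K'(X^n)(Y^n-Y)+\big(K'(X^n)-K'(X)\big)Y .
\]
At each time, the last term tends to zero for $\nn\cdot$ as $n\to\infty$, by Lemma \ref{lem:closure}(iii). Fatou's lemma shows that the bounded function $\rho(t):=\limsup_n\nn{Y^n_t-Y_t}$ satisfies $\sup\rho\le\vartheta\sup\rho$. Thus $\rho=0$ and $(X_t,Y_t)\in\cS_w$. The last claim follows from \eqref{eq:backward} at $t=0$ and Step 1.
\end{proof}

\begin{corollary}\label{cor:reverse}
A random tuple $X_0$ with law $\mu$ is admissible. Let $X$ be the stationary process, let $T>0$ and let $Z\in\cA(X_0,B_{[0,T]})$. Then $\E[Z|X_T]\in\cA(X_T)$, and for every field $z$ with $\nn z<\infty$,
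\begin{equation}\label{eq:reverse}
z(X_T)\cdot\big(Z-\E[Z|X_T]\big)\to0\qquad\text{in }L^1 .
\end{equation}
\end{corollary}

\begin{proof}
Run the stationary process on $(-\infty,0]$. The solution which starts from the point $0$ at time $-t$ is, at time $0$, within $e^{-mt}R_0$ of $X_0$ in $L^2$. By Proposition \ref{prop:picard} it belongs to $\cA(\Gamma)$, where $\Gamma$ is the family of past increments of $B$. Hence $X_0\in\cA(\Gamma)$, and $X_0$ is admissible by Lemmas \ref{lem:tail} and \ref{lem:closure}(ii).

Proposition \ref{prop:picard} now applies to the stationary process. Taking conditional expectations, we get $X_t\in\cA(X_0,B_{[0,t]})$ and $p(X_0)\in\cA(X_0)$. By stationarity, $p(X_t)\in\cA(X_t)$. Since $B_t=X_t-X_0+\int_0^tp(X_s)\,ds$, Lemma \ref{lem:closure} gives
\[
\cA(X_0,B_{[0,T]})=\cA(X_{[0,T]}).
\]
By reversibility, $(X_{T-t})_{t\le T}$ solves the same equation, with a Brownian motion $\hat B$ independent of $X_T$. Thus this space also equals $\cA(X_T,\hat B_{[0,T]})$. Apply Lemma \ref{lem:wick} to $(X_T,\hat B)$.
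\end{proof}

From now on $X$ is stationary, and norms of functions on $\M$ are taken with respect to $\mu$.

\section{Comparing fields on $\M$ with their large $N$ limits}\label{sec:fields}

Let $\cV$ be the space of sequences of fields $v$ such that $v(X_0)\in\cA(X_0)$, modulo those with $\nn v=0$. By Lemma \ref{lem:closure}(i), $v\cdot w$ converges in $L^1(\mu)$ to a constant $\langle v,w\rangle$ when $v,w\in\cV$. A diagonal argument shows that $\cV$ is complete, so it is a separable real Hilbert space in which polynomial fields are dense. Each $v\in\cV$ has a \emph{bounded representative}, obtained by setting $v=0$ where $|v|>\nn v+1$. Let $\cC\subset\cV$ be the closure of the cyclic gradients.

\subsection{The one-particle operator}
The operator $L+A$ is self-adjoint on $L^2(\mu;\M)$ and bounded below by $m$. Its semigroup $S_t$ is given by the Feynman--Kac formula, and it intertwines with $e^{-tL}$:
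\begin{equation}\label{eq:FK}
(S_tv)(X_0)=\E_0\big[J_t^*v(X_t)\big],\qquad De^{-tL}f=S_tDf .
\end{equation}
Since $S_t$ is symmetric, the first identity is equivalent to
\begin{equation}\label{eq:dual}
(S_tv)(X_t)=\E\big[J_tv(X_0)\,\big|\,X_t\big].
\end{equation}

\begin{lemma}\label{lem:Omega}
There is a self-adjoint operator $\Omega\ge m$ on $\cV$ with the following property. If $F$ is continuous on $[m,\infty)$ and vanishes at infinity, and $v\in\cV$, then the sequence $F(L+A)v$ represents $F(\Omega)v$.
\end{lemma}

\begin{proof}
Let $v$ be a bounded representative. By Proposition \ref{prop:picard} and Lemma \ref{lem:wick}, $J_tv(X_0)\in\cA(X_0,B_{[0,t]})$. Then \eqref{eq:dual} and Corollary \ref{cor:reverse} give $S_tv\in\cV$. Thus $S_t$ induces a symmetric semigroup on $\cV$ of norm at most $e^{-mt}$. We have $\|J_t-I\|\le Mt$, and $\nn{v(X_t)-v(X_0)}\to0$ as $t\to0$ when $v$ is polynomial. Hence the semigroup is strongly continuous, and we write it as $e^{-t\Omega}$. Combinations of exponentials are uniformly dense among the functions $F$ in the statement.
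\end{proof}

The next lemma says that, in the limit, every gradient is a cyclic gradient.

\begin{lemma}\label{lem:cyclic}
The subspaces $\cC$ and $\cC^\perp$ are invariant under $e^{-t\Omega}$. If $w\in\cC^\perp$ and $\nn{Df}<\infty$, then $\int Df\cdot w\,d\mu\to0$.
\end{lemma}

\begin{proof}
Take a bounded representative of $w\in\cC^\perp$, and define $\delta$ and $\cS_w$ with the direction $w(X_0)$.

{\it Claim.} If $(Z_1,Z_1'),(Z_2,Z_2')\in\cS_w$, then $\E[Z_1'\cdot Z_2+Z_1\cdot Z_2']\to0$.

{\it Proof of the Claim.} For each self-adjoint polynomial $P$ we have $\delta\tr P(X_0)=\cD P\cdot w\to0$ in $L^1$. This quantity is bounded in every $L^q$. Hence $\delta q\to0$ in $L^1$ for every scalar trace polynomial $q$ in $X_0$. If $Q_1,Q_2$ are trace polynomials in $X_0$ and $B$, then \eqref{eq:wick} gives $\E\,\delta(Q_1\cdot Q_2)=\E\,\delta\,\E_0(Q_1\cdot Q_2)\to0$. The Claim follows by density.

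{\bf Step 1.} {\it Invariance.} Let $v:=(P,0,\dots,0)$, and let $\chi\in C_c^\infty(\R)$ be the identity on a large interval. By Lemma \ref{lem:cutoff}, $v\circ\chi$ is tame. By Lemma \ref{lem:tail}, it coincides with $v$ near $X_t$ outside an exponentially small event. Proposition \ref{prop:picard} therefore gives $(v(X_t),v'(X_t)J_tw)\in\cS_w$. Apply the Claim to this pair and to $(Z_2,0)$, with $Z_2:=(I,0,\dots,0)$. We obtain $\E[\cD P(X_t)\cdot J_tw]\to0$, that is, $\langle\cD P,e^{-t\Omega}w\rangle=0$. So $\cC^\perp$ is invariant, and so is $\cC$ by symmetry.

{\bf Step 2.} {\it Orthogonality to gradients.} Let $v$ be any polynomial field. Then $q_v:=N^{-2}\operatorname{div}v$ is a scalar trace polynomial, and integration by parts gives
\[
\int Df\cdot v\,d\mu=\int f\eta\,d\mu,\qquad \eta:=N(2p\cdot v-q_v).
\]
The field $D\eta=2Av+2(v')^*p-\nabla q_v$ is bounded in $L^2$, since $p$ is $M$-Lipschitz with mean zero. Furthermore,
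\[
D\eta\cdot w=2\,(Aw)\cdot v+2\,p\cdot\delta v-\delta q_v .
\]
By the Claim and Proposition \ref{prop:picard}, $\int D\eta\cdot w\,d\mu\to0$. This holds for every $w\in\cC^\perp$.

Let $\Pi$ be the orthogonal projection of $L^2(\mu;\M)$ onto the closure of the gradients. By \eqref{eq:FK}, $\Pi v=D(2L)^{-1}\eta=\frac12(L+A)^{-1}D\eta$. Since $(L+A)^{-1}w$ represents $\Omega^{-1}w\in\cC^\perp$, we infer
\[
\int v\cdot\Pi w\,d\mu=\frac12\int D\eta\cdot(L+A)^{-1}w\,d\mu\to0 .
\]
Letting $v$ approach $w$ in $\cV$, we get $\nn{\Pi w}=0$, which proves the lemma.
\end{proof}

\begin{proposition}\label{prop:modes}
The space $\cC$ has an orthonormal basis $(e_j)$ with $\Omega e_j=\omega_je_j$, where $m\le\omega_1\le\omega_2\le\cdots$ have no finite accumulation point. There are centered invariant functions $\phi_j=\mathbf 1_{[0,\omega_j+1]}(L)\phi_j$ such that $D\phi_j$ represents $\sqrt{2\omega_j}\,e_j$ and, in every $L^q$ with $q<\infty$,
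\begin{equation}\label{eq:modes}
L\phi_j-\omega_j\phi_j\to0,\qquad D\phi_j\cdot D\phi_k\to2\omega_j\delta_{jk}.
\end{equation}
The limits \eqref{eq:tau} exist, and the $\omega_j$ are given by \eqref{eq:omega}.
\end{proposition}

\begin{proof}
Suppose that $e\in\cC$ has its spectral measure in $[m,\Lambda]$. By a diagonal argument, $e$ is represented by $D\xi$, where $\xi$ is a centered single trace whose polynomial varies slowly with $N$. Let $F$ be continuous, equal to $1$ on $[0,\Lambda]$ and to $0$ on $[\Lambda+1,\infty)$. By \eqref{eq:FK} and Lemma \ref{lem:Omega}, $DF(L)\xi=F(L+A)D\xi$ also represents $e$.

Consequently, $k$ orthonormal such vectors yield $k$ independent centered invariant functions in the range of $\mathbf 1_{[0,\Lambda+1]}(L)$. This forces $m\ell_k\le\Lambda+1$ by Lemma \ref{lem:milman}. Hence $\Omega$ has discrete spectrum on $\cC$.

Apply the construction to $e=\sqrt{2\omega_j}\,e_j$ with $\Lambda=\omega_j$, and set $\phi_j:=F(L)\xi$. Then $D(L-\omega_j)\phi_j$ represents $(\Omega-\omega_j)F(\Omega)e=0$. Now \eqref{eq:modes} follows from \eqref{eq:BE} and \eqref{eq:Lq}.

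The limit $\tau$ exists by Corollary \ref{cor:reverse}. By \eqref{eq:FK},
\[
\Var_\mu(\Tr P)=\frac12\int\cD P\cdot(L+A)^{-1}\cD P\,d\mu\to\frac12\langle\cD P,\Omega^{-1}\cD P\rangle .
\]
Since cyclic gradients are dense in $\cC$, formula \eqref{eq:omega} is the min--max principle for the compact operator $\Omega^{-1}$ on $\cC$.
\end{proof}

\subsection{A compactness lemma}
A field of bounded energy need not belong to $\cV$, since it may have fluctuating invariant coefficients. We show that it is nevertheless detected by its pointwise products with elements of $\cV$.

\begin{lemma}\label{lem:compact}
Let $z$ be a field such that $\|z\|_2$ and $\int z\cdot Lz\,d\mu$ are bounded. If $z\cdot v\to0$ in $L^1(\mu)$ for every polynomial field $v$, then $\|z\|_2\to0$.
\end{lemma}

\begin{proof}
By density, the hypothesis holds for every $v\in\cV$. Fix $\e>0$.

{\bf Step 1.} {\it Reduction to finitely many Gaussian matrices.} Divide $[0,T]$ into $n$ equal intervals, and let $G=(G_1,\dots,G_n)$ be the increments of $B$, normalized to have the law $\gamma$. Set $Z:=z(X_T)$ and $\zeta(G):=\E[Z|G]$.

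Let $f$ be a coordinate of $z$ in an orthonormal basis of $\M$. The Malliavin derivative of $f(X_T)$ at time $s$, with respect to the standard Brownian motion $NB$, is $J_{s,T}^*Df(X_T)$, where $J_{s,T}:=J_TJ_s^{-1}$. We have $\|J_{s,T}\|\le e^{-m(T-s)}$ and $\|\partial_sJ_{s,T}\|\le M$. We apply first the Gaussian Poincar\'e inequality to the Brownian bridges, conditionally on $(X_0,G)$. It involves only the Malliavin derivative minus its average on each interval. We then apply \eqref{eq:BE} in the variable $X_0$. The result is
\[
\E\Var\big(f(X_T)\,\big|\,G\big)\le\Big(\frac{M^2T^3}{n^2}+\frac{e^{-2mT}}{2m}\Big)\|Df\|_2^2 .
\]
The sum of $\|Df\|_2^2$ over the coordinates is $2\int z\cdot Lz\,d\mu$. We may therefore fix $T$ and then $n$ so that $\|Z-\zeta\|_2\le\e$.

The Gaussian Dirichlet energy of $\E[f(X_T)|G]$ is at most $\frac1{2m}\|Df\|_2^2$. Hence the components $\zeta_k$ of $\zeta$ in the Wiener chaos satisfy $\sum_kk\|\zeta_k\|_2^2\le C$. We fix $k_0$ such that $\bar\zeta:=\sum_{k\le k_0}\zeta_k$ satisfies $\|Z-\bar\zeta\|_2\le2\e$.

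{\bf Step 2.} {\it Invariant theory.} Let $(Q_a)$ be a basis of the space of $d$-tuples of self-adjoint noncommutative polynomials in $G$ of degree at most $k_0$. The map $\bar\zeta$ is equivariant and polynomial. By Procesi's theorem,
\[
\bar\zeta=\sum_ag_a(G)\,Q_a(G),
\]
where the $g_a$ are real invariant polynomials of degree at most $k_0$, which depend on $N$. The Gram matrix $(Q_a(G)\cdot Q_b(G))_{a,b}$ converges in $L^2$ to a constant matrix. The limit is positive definite, because free semicircular variables satisfy no polynomial relation. Gaussian hypercontractivity gives $\|g_a\|_4\le3^{k_0/2}\|g_a\|_2$. Therefore $\|\bar\zeta\|_2^2\ge(c-o(1))\sum_a\|g_a\|_2^2$, and the $g_a$ are bounded in $L^4$.

{\bf Step 3.} {\it Conclusion.} By Corollary \ref{cor:reverse}, $\E[Q_a(G)|X_T]=v_a(X_T)$ with $v_a\in\cV$. By \eqref{eq:reverse} and the hypothesis, $Z\cdot Q_a(G)\to0$ in $L^1$. This product is bounded in $L^{3/2}$, so it tends to zero in $L^{4/3}$. Hence $\E[Z\cdot\bar\zeta]\to0$ and $\nn Z^2\le2\e\nn Z$. As $\e$ is arbitrary, the lemma follows.
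\end{proof}

\section{Convergence of the singlet spectrum}\label{sec:spectrum}

\subsection{Regular potentials}
Let $\mathrm{He}_n$ be the Hermite polynomials, orthonormal for the standard Gaussian measure. For a finitely supported sequence $\bn=(n_j)$ of nonnegative integers, set
\[
h_\bn:=\prod_j\mathrm{He}_{n_j}(\phi_j),\qquad\cE(\bn):=\sum_jn_j\omega_j .
\]

\begin{theorem}\label{thm:regular}
Let $W$ be a regular potential. Then the $h_\bn$ are asymptotically orthonormal in $L^2(\mu)$, they satisfy $\|(L-\cE(\bn))h_\bn\|_2\to0$, and $\lambda_k\to\cE_k$ for every $k$. The sequence $(\omega_j)$ is infinite.
\end{theorem}

\begin{proof}
{\bf Step 1.} {\it Upper bound.} For a polynomial $\Phi$ in finitely many variables, \eqref{eq:modes} and \eqref{eq:Lq} give, in $L^2$,
\[
L\Phi(\phi)=\sum_j\partial_j\Phi\,L\phi_j-\frac12\sum_{j,k}\partial_{jk}^2\Phi\,D\phi_j\cdot D\phi_k
=\sum_j\omega_j\big(\phi_j\partial_j\Phi-\partial_{jj}^2\Phi\big)+o(1).
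\]
Thus $(L-\cE(\bn))h_\bn\to0$. Integrating, we get $\int h_\bn\,d\mu\to0$ for $\bn\ne0$. So the joint moments of the $\phi_j$ converge to those of independent standard Gaussian variables, and the $h_\bn$ are asymptotically orthonormal. The min--max principle yields $\limsup\lambda_k\le\cE_k$.

{\bf Step 2.} {\it The lowest additional eigenfunction.} Suppose that $\liminf\lambda_k<\cE_k$ for some $k$, and take the first such $k$. Then $k\ge1$. We pass to a subsequence along which $\lambda_k\to\lambda<\cE_k$, and note that $\lambda\ge m$ by \eqref{eq:BE}.

Let $a\le k$ be the number of indices $l$ with $\cE_l<\lambda$. Then $\lambda_a,\dots,\lambda_k$ tend to $\lambda$, while only $k-a$ sequences $\bn$ satisfy $\cE(\bn)=\lambda$. We can therefore choose a normalized combination $f$ of the invariant eigenfunctions with indices $a,\dots,k$ which is orthogonal to the corresponding $h_\bn$. The other $h_\bn$ have different energies. Consequently,
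\begin{equation}\label{eq:orth}
\int f\,\Phi(\phi)\,d\mu\to0\qquad\text{for every polynomial }\Phi .
\end{equation}
The $h_\bn$ with $\cE(\bn)<\lambda$ asymptotically span the same space as the first $a$ eigenfunctions. Hence, if $g$ is invariant, bounded in $L^2$, and satisfies \eqref{eq:orth} in place of $f$, then
\begin{equation}\label{eq:decay}
\nn{e^{-tL}g}\le e^{-t\lambda}\nn g .
\end{equation}
By \eqref{eq:Lq}, $f$ and $Df$ are bounded in every $L^q$. Also, $\|Df\|_2^2\to2\lambda$.

{\bf Step 3.} {\it For each $v\in\cV$, the function $Df\cdot v$ satisfies \eqref{eq:orth}.} Write $h:=\Phi(\phi)$. Since $\limsup|\int h\,Df\cdot v\,d\mu|\le C\nn v$, it suffices to consider $v=D\phi_j$ and $v\in\cC^\perp$. In the first case,
\[
\int h\,Df\cdot D\phi_j\,d\mu=\int f\,\big(2h\,L\phi_j-Dh\cdot D\phi_j\big)\,d\mu .
\]
By \eqref{eq:modes}, the last factor is a polynomial in $\phi$ up to $o(1)$ in $L^2$, so the integral tends to zero. If $v\in\cC^\perp$ is a bounded representative, then
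\[
\int h\,Df\cdot v\,d\mu=\int D(hf)\cdot v\,d\mu-\sum_j\int f\,\partial_j\Phi(\phi)\,D\phi_j\cdot v\,d\mu .
\]
The first term tends to zero by Lemma \ref{lem:cyclic}. The others do because $\langle e_j,v\rangle=0$.

{\bf Step 4.} {\it Differentiation lowers the energy.} Let $v\in\cV$ be a bounded representative. Then $S_tv$ is bounded too. By \eqref{eq:FK},
\[
(De^{-tL}f\cdot v)(X_0)=\E_0\big[Df(X_t)\cdot J_tv(X_0)\big].
\]
Apply \eqref{eq:reverse} with $z=Df$ and $Z=J_tv(X_0)$, and use \eqref{eq:dual}. This replaces $J_tv(X_0)$ by $(S_tv)(X_t)$, with an error which tends to zero in $L^1$. The error is bounded in $L^4$, so it tends to zero in $L^2$. On the left, $De^{-tL}f=e^{-t\lambda}Df+o(1)$ in $L^2$. We have proved that
\begin{equation}\label{eq:ladder}
e^{-t\lambda}\,Df\cdot v=e^{-tL}\big(Df\cdot S_tv\big)+o(1)\qquad\text{in }L^2 .
\end{equation}
By Step 3, \eqref{eq:decay} applies to $g=Df\cdot S_tv$. Since $|S_tv|^2$ converges in $L^2$ to the constant $\nn{S_tv}^2$, we obtain
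\[
\nn{Df\cdot v}\le\nn{Df\cdot S_tv}\le\sqrt{2\lambda}\,\nn{S_tv}\le\sqrt{2\lambda}\,e^{-mt}\nn v .
\]
Letting $t\to\infty$, we conclude that $Df\cdot v\to0$ in $L^2$.

{\bf Step 5.} {\it Contradiction.} The field $z=Df$ satisfies
\[
\int z\cdot Lz\,d\mu\le\int z\cdot(L+A)z\,d\mu=2\|Lf\|_2^2\le C .
\]
Lemma \ref{lem:compact} gives $\|Df\|_2\to0$, which contradicts $\lambda\ge m$. Thus $\lambda_k\to\cE_k$ for all $k$.

Finally, $\cE_k\le M\ell_k$ by Lemma \ref{lem:milman}, so the number of $\cE_k$ below $E$ grows exponentially. Finitely many frequencies would give polynomial growth.
\end{proof}

\subsection{Polynomial potentials}
We now assume \eqref{H1} or \eqref{H2}, and set $W:=\tr V$. Lemma \ref{lem:trunc} provides a radius $R$ and a regular potential $\tilde W$ which coincides with $W$ on $\{|x|_\infty\le R+1\}$. Objects associated with $\tilde W$ carry a tilde, except for $\phi_j$, $h_\bn$, $\omega_j$ and $\cE_k$. We fix orthonormal singlet eigenfunctions $\tilde\psi_k$ of $\tilde H$.

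\begin{lemma}\label{lem:transfer}
For each $k$, we have $|E_k-\tilde E_k|\le Ce^{-cN}$. Moreover, $\|\psi_0-\tilde\psi_0\|_{L^2(dx)}\le Ce^{-cN}$, and for each $t\in\R$,
\begin{equation}\label{eq:unitary}
\big\|e^{it(H-E_0)}\tilde\psi_k-e^{it\cE_k}\tilde\psi_k\big\|_{L^2(dx)}\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta:=\min\{1,(R+1-|x|_\infty)_+\}$. This function is invariant and $|D\theta|\le1$. It equals $1$ outside a set of $\tilde\mu$-measure at most $e^{-cN}$, and $W=\tilde W$ on its support. With $f_l:=\tilde\psi_l/\tilde\psi_0$, the estimate \eqref{eq:Lq} and H\"older's inequality give
\begin{align*}
\langle\theta\tilde\psi_l,\theta\tilde\psi_{l'}\rangle&=\delta_{ll'}+O(e^{-cN}),\\
\langle\theta\tilde\psi_l,(H-\tilde E_0)\theta\tilde\psi_{l'}\rangle&=\frac12\int D(\theta f_l)\cdot D(\theta f_{l'})\,d\tilde\mu=\tilde\lambda_l\delta_{ll'}+O(e^{-cN}).
\end{align*}
Hence $E_k\le\tilde E_k+Ce^{-cN}$.

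Under \eqref{H2}, the reverse inequality follows from $W\ge\tilde W$. Under \eqref{H1}, we exchange the roles of $W$ and $\tilde W$, which is allowed as soon as $\lambda_k$ is bounded. This is the case for $k=0$. So $|E_0-\tilde E_0|\le Ce^{-cN}$, every $\lambda_k$ is bounded by the first inequality, and the exchange is allowed for every $k$.

In particular $E_k-E_0\to\cE_k$, and $\cE_1>0$. The vector $\theta\tilde\psi_0\ge0$ has energy $E_0+O(e^{-cN})$, so it is exponentially close to $\psi_0$. More generally, the vectors $\theta\tilde\psi_k$ asymptotically saturate the min--max principle for $H$. By induction on the distinct values of the $\cE_k$, the spectral measure of $H-E_0$ in $\theta\tilde\psi_k$ concentrates at $\cE_k$. This gives \eqref{eq:unitary}.
\end{proof}

We can now state and prove the main theorem. For a self-adjoint polynomial $P$, set $\xi_P:=\Tr P-\int\Tr P\,\psi_0^2\,dx$ and $\xi_P(t):=e^{itH}\xi_Pe^{-itH}$. Let $a_j^*,a_j$ be the creation and annihilation operators of a bosonic Fock space with vacuum $|0\rangle$.

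\begin{theorem}\label{thm:main}
Assume \eqref{H1} or \eqref{H2}. Then the following hold.
\begin{itemize}
\item[(i)] The limits \eqref{eq:tau} exist. The frequencies \eqref{eq:omega} are positive and finite, and they tend to infinity.
\item[(ii)] For every $k\ge0$, we have $E_k-E_0\to\cE_k$.
\item[(iii)] There are real linear forms $c_j$ with $\sum_jc_j(P)^2=\sigma(P)$ such that, for all self-adjoint polynomials $P_1,\dots,P_n$ and all $t_1,\dots,t_n\in\R$,
\[
\big\langle\psi_0,e^{i\xi_{P_1}(t_1)}\cdots e^{i\xi_{P_n}(t_n)}\psi_0\big\rangle\to
\langle0|\,e^{i\Xi_{P_1}(t_1)}\cdots e^{i\Xi_{P_n}(t_n)}\,|0\rangle,
\]
where $\Xi_P(t):=\sum_jc_j(P)\big(e^{i\omega_jt}a_j^*+e^{-i\omega_jt}a_j\big)$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) The measure $\psi_0^2\,dx$ has bounded moments. Indeed, for $f=|x|^k$,
\[
\int(N^2W-E_0)f^2\psi_0^2\,dx\le\langle f\psi_0,(H-E_0)f\psi_0\rangle=\frac12\int|Df|^2\psi_0^2\,dx .
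\]
Since $W\ge c|x|^2-C$ and $E_0\le CN^2$, induction on $k$ bounds $\int|x|^{2k}\psi_0^2\,dx$. The same holds for $\tilde\psi_0$. Now $|\Tr P|\le CN^C(1+|x|)^C$, and $\psi_0$ is exponentially close to $\tilde\psi_0$. So the means and the variances of $\Tr P$ in the two states differ by $o(1)$. Proposition \ref{prop:modes} and Theorem \ref{thm:regular}, applied to $\tilde W$, give (i).

(ii) This follows from Theorem \ref{thm:regular} and Lemma \ref{lem:transfer}.

(iii) Set $c_j(P):=\langle\cD P,e_j\rangle/\sqrt{2\omega_j}$. The sum of their squares is $\frac12\langle\cD P,\Omega^{-1}\cD P\rangle=\sigma(P)$. By \eqref{eq:BE} for $\tilde\mu$,
\begin{equation}\label{eq:linear}
\lim_{J\to\infty}\ \limsup_{N\to\infty}\Big\|\xi_P-\sum_{j\le J}c_j(P)\phi_j\Big\|_{L^2(\tilde\mu)}=0 .
\end{equation}
Realize the Fock space as the $L^2$ space of independent standard Gaussian variables $y_j=a_j^*+a_j$. For $\Psi\in L^2(dx)$ and $F$ in the Fock space, write $\Psi\rightsquigarrow F$ if, for each $\e>0$, some complex polynomial $\Phi$ satisfies
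\[
\|F-\Phi(y)\|<\e\qquad\text{and}\qquad\limsup_{N\to\infty}\|\Psi-\Phi(\phi)\tilde\psi_0\|_{L^2(dx)}<\e .
\]
This relation implies the convergence of inner products, and $\psi_0\rightsquigarrow1$.

Each $h_\bn\tilde\psi_0$ is asymptotically a combination of the $\tilde\psi_k$ with $\cE_k=\cE(\bn)$. Hence \eqref{eq:unitary} shows that $\Psi\rightsquigarrow F$ implies $e^{it(H-E_0)}\Psi\rightsquigarrow e^{it\sum_j\omega_ja_j^*a_j}F$. The $\phi_j$ converge to the $y_j$ in law, with all moments. Together with \eqref{eq:linear}, this shows that $\Psi\rightsquigarrow F$ also implies $e^{i\xi_P}\Psi\rightsquigarrow e^{i\Xi_P(0)}F$. Composing these two operations proves (iii).
\end{proof}

\section{Further implications: Hagedorn growth and deconfinement}\label{sec:further}

Let $n(E)$ be the number of indices $k$ with $\cE_k\le E$, and recall the definition \eqref{eq:Z} of $Z_N$.

\begin{theorem}\label{thm:thermal}
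Assume \eqref{H1} or \eqref{H2}. There are constants $0<m_-\le m_+<\infty$ and $\beta_0>0$ such that the following hold.
\begin{itemize}
\item[(i)] $\displaystyle\frac{\log d}{m_+}\le\liminf_{E\to\infty}\frac{\log n(E)}E\le\limsup_{E\to\infty}\frac{\log n(E)}E\le\frac{\log d}{m_-}$.
\item[(ii)] If $\beta>(\log d)/m_-$, then $Z_N(\beta)\to\prod_j(1-e^{-\beta\omega_j})^{-1}<\infty$.
\item[(iii)] If $0<\beta<\beta_0$, then $cN^2\le\log Z_N(\beta)\le CN^2$ for large $N$, with constants $c,C>0$ which depend on $\beta$.
\end{itemize}
Under \eqref{H1} we may take $m_-=m$. Under \eqref{H2} we may take $m_\pm=1+O(g)$ and $\beta_0=\log d-O(g)$.
\end{theorem}

\begin{proof}
Let $\tilde m,\tilde M$ be the constants of $\tilde W$, and set $m_+:=\tilde M$. Set $m_-:=m$ under \eqref{H1} and $m_-:=\tilde m$ under \eqref{H2}. In the second case $E_k\ge\tilde E_k$ for all $k$. So in both cases Lemmas \ref{lem:milman} and \ref{lem:transfer} give
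\begin{equation}\label{eq:sandwich}
E_k-E_0\ge m_-\ell_k(N)-o(1)\quad\text{uniformly in }k,\qquad m_-\ell_k\le\cE_k\le m_+\ell_k .
\end{equation}
Part (i) follows from \eqref{eq:an}. Part (ii) follows from \eqref{eq:an}, Theorem \ref{thm:main}(ii) and dominated convergence. Dropping the singlet condition in the oscillator, we also get $Z_N(\beta)\le2(1-e^{-\beta m_-})^{-dN^2}$. It remains to prove the lower bound in (iii).

Let the superscript $\circ$ refer to the potential $W^\circ=|x|^2/2$, and fix $\beta_1\in[\frac12\log d,\log d]$. As in \cite{Sun,AMMPV}, averaging over the Haar measure of $U(N)$ gives
\[
Z^\circ_N(\beta_1)=\int\exp\Big(d\sum_{k\ge1}\frac{e^{-k\beta_1}}k|\Tr U^k|^2\Big)dU
\ge\frac{(de^{-\beta_1})^n}{n!}\int|\Tr U|^{2n}dU
\]
for every $n$. The last integral is the number of permutations of $n$ letters with no increasing subsequence of length $N+1$ \cite{Rai}. The proportion of the remaining permutations is at most $\binom nN/N!\le(e^2n/N^2)^N$. Choosing $n=\lfloor N^2/10\rfloor$, we obtain
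\begin{equation}\label{eq:free}
\log Z_N^\circ(\beta_1)\ge\frac{N^2}{10}(\log d-\beta_1)-C .
\end{equation}

Use the singlet Gibbs state of $H^\circ$ at inverse temperature $\beta_1$ as a trial state in the Gibbs variational principle for $H$. If $\nu$ is the distribution of $x$ in this state, then for $\beta\le\beta_1$,
\begin{equation}\label{eq:gibbs}
\log Z_N(\beta)\ge\log Z_N^\circ(\beta_1)-\beta N^2\int(W-W^\circ)\,d\nu-\beta(E_0^\circ-E_0).
\end{equation}
By Mehler's formula, $\nu$ is a mixture over $U$ of the centered Gaussian measures with densities proportional to
\[
\exp\Big(-\frac{N^2}{\sinh\beta_1}\big(|x|^2\cosh\beta_1-x\cdot UxU^*\big)\Big).
\]
Their covariances are at most $\frac12\coth(\beta_1/2)$ times that of $\gamma$. The convex functions $\tr x_i^{2k}$ therefore have bounded $\nu$-integrals. By H\"older's inequality, so does $|\tr P|$ for every polynomial $P$.

Under \eqref{H1}, the last two terms of \eqref{eq:gibbs} add up to at least $-C\beta N^2$. Taking $\beta_1=\frac12\log d$ proves (iii) for small $\beta$. Under \eqref{H2}, we have $E_0\ge E_0^\circ$ and $\int(W-W^\circ)\,d\nu\le C(d)g$. Taking $\beta_1=\beta$ proves (iii) for $\frac12\log d\le\beta<\log d-C(d)g$. Smaller values of $\beta$ are covered by monotonicity.
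\end{proof}

\begin{remark}
By (ii) and (iii), every limit point of $N^{-2}\log Z_N$ vanishes for large $\beta$ and is positive for small $\beta$. So it is not analytic, and a phase transition does occur. We do not determine its order, and we do not prove that the two exponents in (i) coincide. The potential \eqref{eq:YM} at large $g$, and its massless version, are not covered by our argument.
\end{remark}

\appendix

\section{Truncation of polynomial potentials}\label{app:trunc}

\begin{lemma}\label{lem:trunc}
Assume \eqref{H1} or \eqref{H2}, and let $W=\tr V$. There are $R,c>0$ and a regular potential $\tilde W$, with constants $\tilde m,\tilde M$, such that $\tilde W=W$ on $\{|x|_\infty\le R+1\}$ and $\tilde\mu(|x|_\infty>R)\le e^{-cN}$. Under \eqref{H1}, we also have $\mu(|x|_\infty>R)\le e^{-cN}$. Under \eqref{H2}, we have $\tilde W\le W$ and $|\tilde m-1|+|\tilde M-1|\le C(d)g$.
\end{lemma}

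\begin{proof}
Under \eqref{H2}, set $m:=1$ and assume $g_0\le1$. Consider any regular potential $\tilde W$ with $\tilde m\ge m/2$ which coincides with $W$ on $\{|x|_\infty\le3\}$. The complement of this set has exponentially small $\gamma$-measure, so $\int(\tilde W-W)\,d\gamma\to0$. By Lemma \ref{lem:tail}, we can therefore fix $R\ge3$ \emph{before} choosing $\tilde W$, in such a way that the required tail bounds hold. Under \eqref{H2}, $R$ depends only on $d$. Let $\chi\in C_c^\infty(\R)$ be the identity on $[-R-3,R+3]$, with $|\chi'|\le1$.

{\it Case \eqref{H2}.} Set
\[
\tilde W(x):=\frac12|x|^2-g\sum_{i<j}\tr[\chi(x_i),\chi(x_j)]^2 .
\]
By Lemma \ref{lem:cutoff}, $\nabla\tilde W$ is tame and $\|\nabla^2\tilde W-I\|\le C(d)g$. Hence $\tilde m\ge1/2$ if $g_0$ is small. In an eigenbasis of $a$ we see that $-\tr[\chi(a),b]^2\le-\tr[a,b]^2$ for Hermitian $a,b$. Using this twice gives $\tilde W\le W$.

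{\it Case \eqref{H1}.} Choose a smooth even function $\varphi$ which vanishes on $[-R-1,R+1]$, has $\varphi''>0$ outside this interval, and satisfies $\varphi'(t)=t$ for large $|t|$. Set
\[
\tilde W(x):=W(\chi(x))+\kappa\sum_i\tr\varphi(x_i).
\]
The gradient of the last sum is $(\varphi'(x_i))_i$, and $t-\varphi'(t)$ has compact support. So $\nabla\tilde W$ is tame by Lemma \ref{lem:cutoff}.

Fix $x,h\in\M$, and let $\pi_i$ be the spectral projection of $x_i$ on $[-R-2,R+2]$. Write $h=h'+h''$ with $h'_i:=\pi_ih_i\pi_i$. For small $t$ we have $\chi(x+th')=\chi(x)+th'$. Thus the Hessian of $W\circ\chi$ in the direction $h'$ is at least $m^2|h'|^2$. The norm of this Hessian is bounded by a constant $C$ which does not depend on $\kappa$.

In an eigenbasis of $x_i$, with eigenvalues $s_a$, the Hessian of $\tr\varphi(x_i)$ multiplies the entry $(a,b)$ by the divided difference of $\varphi'$ at $s_a,s_b$. This number is nonnegative. It is at least some $c_0>0$ if $\max(|s_a|,|s_b|)\ge R+2$. Altogether,
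\[
h\cdot\nabla^2\tilde W(x)h\ge m^2|h'|^2-2C|h'|\,|h''|+(\kappa c_0-C)|h''|^2 .
\]
For large $\kappa$, this is at least $\frac{m^2}4|h|^2$.
\end{proof}

\end{document}
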